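\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ol}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

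\title[Total absolute curvature up to dimension six]
{Total absolute curvature and rigidity\\ in Cartan-Hadamard manifolds\\ of dimension at most six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Chern-Lashof theorem in Cartan-Hadamard manifolds of dimension $n\leq 6$: the total absolute curvature of a closed submanifold is at least the volume of the unit sphere in $\R^n$, and only boundaries of flat convex sets attain this value. In particular, the total curvature conjecture for convex hypersurfaces, previously known for $n\leq 4$, holds in dimensions five and six. The proof integrates a Thom form over the subgradient graph of the solution to an obstacle problem, whose coefficients are adapted to that solution by a fixed point argument.
\end{abstract}


\maketitle

\section{Introduction}

Let $M^n$, $n\geq 2$, be a Cartan-Hadamard manifold, that is, a Riemannian manifold which is complete, simply connected, and has sectional curvature $K\leq 0$. Let $\Gamma$ be a closed connected manifold of positive dimension immersed in $M$, with second fundamental form $\II$. Its \emph{total absolute curvature} is
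$$
\tilde\G(\Gamma):=\frac12\int\big|\det\langle\II,\nu\rangle\big|,
$$
where the integral is taken over all unit normals $\nu$ of $\Gamma$. For hypersurfaces this is $\int_\Gamma|GK|$, where $GK$ denotes the Gauss-Kronecker curvature. In $\R^n$, the theorem of Chern and Lashof \cite{CL} states that $\tilde\G(\Gamma)$ is at least the volume $|\S^{n-1}|$ of the unit sphere, with equality precisely when $\Gamma$ is embedded as a convex hypersurface of an affine subspace. The problem of extending this theorem to $M$ goes back to Willmore-Saleemi \cite{WS} and Gromov \cite[p.~66]{BGS}. We solve it up to dimension six:

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a smooth closed submanifold immersed in $M^n$, where $n\leq 6$. Then
\begin{equation}\label{eq:main}
\tilde\G(\Gamma)\geq|\S^{n-1}|,
\end{equation}
with equality if and only if $\Gamma$ is embedded as the relative boundary of a flat compact convex set.
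\end{theorem}

A compact convex set in $M$ is the closure of a convex totally geodesic submanifold, its \emph{relative interior} \cite[Thm.~1.6]{CG}, and we call the set \emph{flat} if that submanifold is flat. So a hypersurface achieves equality in \eqref{eq:main} exactly when it bounds a flat \emph{convex body}, i.e., a flat compact convex set of dimension $n$. For boundaries of convex bodies, or \emph{convex hypersurfaces}, no regularity is needed. Their total curvature is defined as $\G(\Gamma):=\lim_{t\to0^+}\int_{\Gamma^t}GK$, where $\Gamma^t$ are the outer parallel hypersurfaces, which are $\C^{1,1}$ \cite{GSp}.

\begin{theorem}\label{thm:convex}
Let $\Gamma\subset M^n$ be a convex hypersurface, where $n\leq 6$. Then $\G(\Gamma)\geq|\S^{n-1}|$, with equality only if the convex body bounded by $\Gamma$ is flat.
\end{theorem}

For surfaces in $M^3$ the inequality comes from the Gauss-Bonnet theorem \cite{Kl}. The case of equality was settled there by Ghomi, Hoisington, Raffaelli, and Stavroulakis \cite{GHRS}, after Schroeder and Strake \cite{SS} had treated strictly convex surfaces. Very recently Ghomi and Stavroulakis \cite{GS} proved Theorem \ref{thm:convex} for $n=4$, and for all $n$ when $M$ is symmetric, locally conformally flat, or sufficiently pinched. See \cite{G1,G2,GS0} for earlier results under additional curvature hypotheses. For general $M$ the inequality had remained open in every dimension $n\geq5$. It implies the Euclidean isoperimetric inequality in $M$ \cite{Kl,GSp}, which has lately been proved by other means \cite{CGW,OAI}.

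We work in the framework of \cite{GS}, where a Thom form is integrated over the subgradient graph of a convex envelope $u$. This expresses $|\S^{n-1}|$ as an alternating sum of integrals against measures $\mu_0,\mu_1,\mu_2,\dots$, where $\mu_j$ has degree $j$ in the curvature of $M$ (Proposition \ref{prop:thom}). The part of $\mu_0$ over the contact set of $u$ is controlled by $\tilde\G(\Gamma)$, and $\mu_1$ enters with a favorable sign, but $\mu_2$ does not. Making $u$ more convex lets $\mu_1$ absorb $\mu_2$, at the cost of creating $\mu_0$-mass off the contact set. When $n=4$, the measure $\mu_2$ does not charge the singularities of $u$. When $n\geq5$ it does, and this is the main difficulty.

To overcome it, we do not balance these terms pointwise, but only after integration over each subdifferential of $u$. A contraction property of the measures $\mu_j$ shows that every convex function has a suitable modulus of convexity, which we call a gauge (Proposition \ref{prop:gauge}). The gauge depends on $u$, while $u$ is to be constructed from the gauge, so we obtain the two together from Brouwer's theorem (Proposition \ref{prop:obstacle}). The balance requires the quadratic Gauss-Bonnet curvature to be less than half the square of the linear one. This holds on five-dimensional subspaces (Proposition \ref{prop:algebra}), which is enough at the singularities of $u$ when $n\leq6$. The resulting estimate has a remainder term, which yields the rigidity.

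Both theorems are conjectured to hold for all $n$. We have not been able to decide this for $n\geq 7$; Note \ref{note:limit} indicates where our argument stops.

\section{Pfaffians of the Curvature Tensor}

From now on $2\leq n\leq6$, $M$ is oriented, and $\log_p:=\exp_p^{-1}$. Let $R$ be the curvature tensor of $M$, with $R(x,y,x,y)=K$ for orthonormal vectors $x$, $y$. Given $y_1,\dots,y_{2j}\in T_pM$, take the Pfaffian of the skew matrix of $2$-forms $-R(\cdot,\cdot,y_a,y_b)$, and let $\Pf(y_1,\dots,y_{2j})$ be its value on $(y_1,\dots,y_{2j})$. This is quadratic in each vector. For a symmetric operator $B\geq0$ on $T_pM$, write $B=\sum_{i=1}^ny_i\otimes y_i$ and set
$$
S_j(B):=\sum_{|I|=2j}\Pf(y_I),
$$
where $I\subset\{1,\dots,n\}$, $y_I:=(y_i)_{i\in I}$, and $S_0:=1$. These are the Gauss-Bonnet curvatures of the algebraic curvature tensor $T_{ijkl}:=-R(y_i,y_j,y_k,y_l)$ on $\R^n$. In particular
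\begin{equation}\label{eq:S12}
2S_1=\scal,\qquad 8S_2=\scal^2-4|\Ric|^2+|T|^2,
\end{equation}
where $\scal$ and $\Ric$ are the contractions of $T$, and $|T|^2:=\sum T_{ijkl}^2$. Being orthogonally invariant, they do not depend on the choice of $y_i$. They are continuous in $(p,B)$ and homogeneous of degree $2j$ in $B$. Since $T$ has nonnegative sectional curvature,
\begin{equation}\label{eq:milnor}
\Pf(y_I)\geq0\qquad\text{when}\quad|I|=2\text{ or }4.
\end{equation}
The case $|I|=4$ is Milnor's theorem that the Gauss-Bonnet integrand in dimension four is nonnegative when the sectional curvature does not change sign \cite{Ch2}.

\begin{proposition}\label{prop:algebra}
There are absolute constants $c_0>0$ and $0<\gamma<1/\sqrt2$ such that $S_2\leq S_1^2$, $|S_3|\leq c_0S_1^3$, and
$$
S_2(B)\leq\gamma^2S_1(B)^2\qquad\text{if}\quad\operatorname{rank}B\leq5.
$$
\end{proposition}

\begin{proof}
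Let $T$ be an algebraic curvature tensor on $\R^m$ with nonnegative sectional curvature. Its sectional curvatures determine it and do not exceed $S_1$. So $S_1=0$ only if $T=0$, and the tensors with $S_1=1$ form a compact set. This gives $c_0$.

The Jacobi operators $J_x:=T(\cdot,x,\cdot,x)$ are positive semidefinite. Thus $\tr(J_x^2)\leq(\tr J_x)^2$, with equality only if $J_x$ has rank at most one. Average this inequality over a standard Gaussian vector $x$. Since $\sum T_{ijkl}T_{ikjl}=|T|^2/2$ by the first Bianchi identity, we obtain
$$
|\Ric|^2+\tfrac32|T|^2\leq\scal^2+2|\Ric|^2.
$$
Together with \eqref{eq:S12} and $|\Ric|^2\geq\scal^2/m$, this yields
\begin{equation}\label{eq:S2}
S_2\leq\frac{5}{24}\big(\scal^2-2|\Ric|^2\big)\leq\frac56\Big(1-\frac2m\Big)S_1^2.
\end{equation}
Hence $S_2\leq S_1^2$. If $\operatorname{rank}B\leq5$, we may take $m=5$ by discarding or adding zero vectors $y_i$. Then \eqref{eq:S2} reads $S_2\leq S_1^2/2$. If equality held with $T\neq0$, then $T$ would be Einstein and $J_x$ would have rank exactly one for every unit vector $x$. Since $J_xx=0$, the images of these operators would form a continuous tangent line field on $\S^4$, which is impossible. Compactness now gives $\gamma$.
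\end{proof}

For $A>0$ set $P_j(A):=S_j(A^{-1})\det A$, which is homogeneous of degree $n-2j$.

\begin{lemma}\label{lem:monotone}
For $j=1,2$, the functions $S_j$ and $P_j$ are nondecreasing with respect to the order of symmetric operators, and $A\mapsto S_j(A^{-1})$ is convex.
\end{lemma}

\begin{proof}
Given $A,A'>0$, there are vectors $y_i$ and numbers $\lambda_i>0$ such that $A_t:=(1-t)A+tA'$ has inverse $\sum y_i\otimes y_i/\lambda_i(t)$, where $\lambda_i(t):=1-t+t\lambda_i$. Thus
$$
S_j(A_t^{-1})=\sum_{|I|=2j}\frac{\Pf(y_I)}{\prod_{i\in I}\lambda_i(t)},\qquad
P_j(A_t)=\det A\sum_{|I|=2j}\Pf(y_I)\prod_{i\notin I}\lambda_i(t).
$$
By \eqref{eq:milnor}, each term of the first sum is convex in $t$. If $A'\geq A$, then $\lambda_i\geq1$, which gives the monotonicity. For $S_j$ it extends to semidefinite operators by continuity.
\end{proof}

\section{Curvature Measures of Convex Functions}\label{sec:measures}

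Here we describe the measures $\mu_j$. The material of Sections \ref{subsec:graph} and \ref{subsec:tangent} is due in this setting to Ghomi and Stavroulakis \cite[Secs.~2, 3]{GS}, and has its roots in \cite{Ch1,MQ,Mi,Fu}. We include short proofs of what we use.

\subsection{The integral formula}\label{subsec:graph}
Let $u$ be a convex Lipschitz function on a compact convex set $C\subset M$. Its \emph{subdifferential} $\partial u(p)$ at $p\in C$ is the closed convex set of all $v\in T_pM$ such that
$$
u(q)\geq u(p)+\langle v,\log_pq\rangle\qquad\text{for all }q\in C.
$$
By convexity it is enough to check this for $q$ near $p$. The union of these sets is the \emph{subgradient graph} $\Sigma_u\subset TM$.

If $(p,v),(q,w)\in\Sigma_u$, then $\langle v,\log_pq\rangle+\langle w,\log_qp\rangle\leq0$. So the convex function $t\mapsto\dist(\exp_ptv,\exp_qtw)$ is nondecreasing for $t\geq0$. Furthermore, if $\rho_u(z)$ is the minimum point of $u+\dist(\cdot,z)^2/2$, then $\log_{\rho_u(z)}z\in\partial u(\rho_u(z))$. It follows that $\rho_u\colon M\to C$ is $1$-Lipschitz, and that the diffeomorphism $(p,v)\mapsto(p,\exp_pv)$ carries $\Sigma_u$ onto $\{(\rho_u(z),z)\mid z\in M\}$. Thus $\Sigma_u$ is a Lipschitz $n$-manifold, which we orient by the parameter $z$.

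Let $e_i$ be a positive orthonormal frame on $M$. A tangent vector of $TM$ has a horizontal part $X$ and a vertical part $Y$. Set $\vartheta_i:=\langle Y,e_i\rangle$, and let $\omega_{ab}$ be the pullback of $-R(\cdot,\cdot,e_a,e_b)$ to $TM$. The $n$-forms
$$
W_j:=\frac{1}{2^jj!(n-2j)!}\sum_{\pi}\operatorname{sgn}(\pi)\,
\omega_{\pi_1\pi_2}\wedge\dots\wedge\omega_{\pi_{2j-1}\pi_{2j}}\wedge\vartheta_{\pi_{2j+1}}\wedge\dots\wedge\vartheta_{\pi_n},
$$
where $\pi$ runs over permutations, are independent of the frame. Put $W_j:=0$ for $2j>n$. Integration of $W_j$ over $\Sigma_u$ defines a signed measure $\mu_j=\mu_j^u$ on $TM$.

Since $\rho_u$ is $1$-Lipschitz, the total variation of $\mu^u_j$ on any compact subset of $TM$ is bounded independently of $u$. For the same reason, and by weak continuity of minors, $\mu_j^{u_i}\to\mu_j^u$ weakly whenever $\rho_{u_i}\to\rho_u$ pointwise. This is the case if $u_i\to u$ uniformly on $C$. Set
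$$
\sigma(v):=\frac{1-|v|^2}{2}.
$$

\begin{proposition}\label{prop:thom}
Let $f_0\colon\R\to\R$ be a smooth function which vanishes near $-\infty$, and $f_j(s):=\int_{-\infty}^sf_{j-1}$. Then
$$
\sum_{j=0}^3(-1)^j\int f_j(\sigma)\,d\mu_j=\int_{\R^n}f_0(\sigma(v))\,dv.
$$
\end{proposition}

\begin{proof}
We have $d\sigma\wedge W_0=0$ and $dW_j=d\sigma\wedge W_{j+1}$ \cite[Prop.~2.1]{GS}. Indeed these identities result from comparing powers of $a$ in the statement that the Mathai-Quillen forms $e^{a\sigma}\sum(-a)^{-j}W_j$, $a>0$, are closed \cite{MQ}. Hence $\Theta:=\sum(-1)^jf_j(\sigma)W_j$ is closed. Contracting $\rho_u$ along geodesics to a point $o\in C$ deforms $\Sigma_u$ to the fiber $T_oM$. During this Lipschitz homotopy the pullback of $\Theta$ vanishes for $z$ outside a fixed compact set. So $\int_{\Sigma_u}\Theta=\int_{T_oM}\Theta$ by Stokes' theorem, and only the term $j=0$ survives on $T_oM$.
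\end{proof}

\subsection{Tangent spaces}\label{subsec:tangent}
We call a point $(p,v)\in\Sigma_u$ \emph{regular} if $\rho_u$ is differentiable at $\exp_pv$. Almost all points are regular. Let $(X,Y)\neq0$ be tangent to $\Sigma_u$ at such a point, and $J$ be the Jacobi field along $\exp_ptv$ with initial data $(X,Y)$. By the monotonicity of distances noted above, $|J|$ is nondecreasing, so $\langle X,Y\rangle\geq0$. Since $K\leq0$, it follows that $J(1)$ stays nonzero when $v$ is scaled down to $0$ with $(X,Y)$ fixed. Hence $(X,Y)\mapsto X+Y$ preserves orientation. So does $(X,Y)\mapsto sX+Y$ for all $s>0$, and letting $s\to0$ shows that $\mu_0\geq0$.

In the rest of this section the domain of $u$ is a closed geodesic ball $\Omega$. In local coordinates $u$ is semiconvex on $\inte\Omega$ \cite{Ba}. We say that $u$ is \emph{twice differentiable} at a point if it has a second order Taylor expansion there.

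\begin{lemma}\label{lem:tangent}
Let $(p,v)\in\Sigma_u$ be a regular point with $p\in\inte\Omega$. There are a positive orthonormal basis $e_i$ of $T_pM$ and numbers $a_i,b_i\geq0$ such that the vectors $(b_ie_i,a_ie_i)$ form a positive basis for the tangent space of $\Sigma_u$. Moreover:
\begin{enumerate}
\item[(i)] If all $b_i>0$, then $u$ is twice differentiable at $p$, with $\nabla u=v$ and $\nabla^2u=\diag(a_i/b_i)$.
\item[(ii)] If all $a_i>0$, set $B:=\diag(b_i/a_i)$. Then for every $H>0$ with $H^{-1}>B$, and all small $x\neq0$,
$$
u(\exp_px)>u(p)+\langle v,x\rangle+\tfrac12\langle Hx,x\rangle.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Use normal coordinates $x$ on a small ball about $p$, and choose $c>0$ so that $\tilde u:=u+c|x|^2/2$ is strongly convex in the Euclidean sense. The Legendre transform $w$ of $\tilde u$ is $\C^{1,1}$, and $\xi\mapsto(Dw(\xi),\xi-cDw(\xi))$ parametrizes $\Sigma_u$ near $(p,v)$, if we identify vectors with covectors. Since $\Sigma_u$ has a tangent space at $(p,v)$, the Lipschitz map $Dw$ is differentiable at $v$. Its derivative is symmetric and positive semidefinite, say $\diag(b_i)$. As the Christoffel symbols vanish at $p$, we obtain the stated basis with $a_i=1-cb_i$. These numbers are nonnegative because $\langle X,Y\rangle\geq0$.

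If all $b_i>0$, then $v$ is an isolated point of the convex set $\partial\tilde u(0)=Dw^{-1}(0)$, and so is its only point. Thus the subgradients $\xi$ of $\tilde u$ at $x$ tend to $v$ as $x\to0$, and $Dw(\xi)=x$ gives $\xi=v+\diag(1/b_i)x+o(|x|)$. This proves (i).

In case (ii), $(H+cI)^{-1}>\diag(b_i)$. Substitute $\xi=v+(H+cI)x$ in the inequality $\tilde u(x)\geq\langle\xi,x\rangle-w(\xi)$, and expand $w$ to second order at $v$, where $w(v)=-u(p)$ and $Dw(v)=0$. This proves (ii).
\end{proof}

On the basis given by the lemma, $W_j$ takes the value
\begin{equation}\label{eq:density}
m_j:=\sum_{|I|=2j}\Pf(e_I)\prod_{i\in I}b_i\prod_{i\notin I}a_i.
\end{equation}
So the densities of the measures $\mu_j$ are equal to $m_j$, up to a common positive factor. In particular $\mu_1,\mu_2\geq0$ over $\inte\Omega$, by \eqref{eq:milnor}. Where $m_0>0$, the operator $B$ is defined and $m_j=S_j(B)m_0$. If $u$ is smooth and $\nabla^2u>0$, then $\mu_j$ is the image of $P_j(\nabla^2u)\,d\mathrm{vol}$ under $\nabla u$.

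\subsection{Smoothing}
We say that a function $\tau$ on $TM|_\Omega$ is a \emph{gauge} if it is positive and continuous, and $\sqrt\tau$ is convex on each fiber. Gauges form a convex set. The next lemma shows that a bound on the Hessian in terms of a gauge extends to the singularities of $u$. Convexity in the fibers plays the same role here as the condition of Ma, Trudinger, and Wang \cite{MTW} does in optimal transport.

\begin{lemma}\label{lem:smooth}
On any closed ball $U\subset\inte\Omega$, $u$ is the uniform limit of smooth functions $\phi_i$ with $\nabla^2\phi_i>0$ and $|\nabla\phi_i|\leq\operatorname{Lip}(u)+1$. The convergence is $\C^1$ if $u$ is $\C^1$. Suppose further that $j\in\{1,2\}$, $\tau$ is a gauge, and at almost every point of $\Omega$
$$
\tau(\nabla u)^jS_j(H^{-1})\leq1\qquad\text{for all}\quad H>\nabla^2u.
$$
Then we may require that $\tau(\nabla\phi_i)^jS_j\big((\nabla^2\phi_i)^{-1}\big)\leq1+1/i$ on $U$. Consequently $\tau^j\mu_j\leq\mu_0$ over $\inte\Omega$.
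\end{lemma}

\begin{proof}
We work in a global chart, regarding gradients as covectors and Hessians as bilinear forms. Since $u$ is semiconvex, it is twice differentiable almost everywhere. Its second distributional derivative is a measure whose singular part is nonnegative and whose density is the pointwise second derivative \cite[Ch.~6]{EG}. Denote mollification at scale $r$ by a bar. As $du$ is bounded and the Christoffel symbols are smooth,
$$
d\ol u=\ol{du},\qquad\nabla^2\ol u\geq\ol{\nabla^2u}-O(r).
$$
Let $g$ be the metric of $M$, and $h$ be half the squared distance from a point, so that $\nabla^2h\geq g$. Given $\eta>0$, set $A:=\nabla^2u+\eta g$ and $\phi:=\ol u+2\eta h$. If $r$ is small in terms of $\eta$, then $\nabla^2\phi\geq\ol A>0$ on $U$. Letting $\eta\to0$ gives the first two claims.

For $x\in U$ let $\mathcal K_x$ be the set of $H>0$ with $S_j(x,H^{-1})\leq1+\eta$. By Lemma \ref{lem:monotone}, $\mathcal K_x$ is convex and is preserved by adding positive semidefinite forms. Note that $du$ and $A^{-1}$ are bounded independently of $r$. So, if $r$ is small, the hypothesis and uniform continuity yield
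$$
A(z)\in\sqrt{\tau(x,du(z))}\;\mathcal K_x
$$
for almost all $z$ within distance $r$ of $x$. Average over $z$. By Jensen's inequality, the mean of the scalar factor is at least $\sqrt{\tau(x,d\ol u(x))}$. Hence
$$
\tau(d\ol u)^jS_j\big((\nabla^2\phi)^{-1}\big)\leq1+\eta
$$
on $U$. Since $d\phi-d\ol u=O(\eta)$, the third claim follows. It says that $\tau^j\mu_j^{\phi_i}\leq(1+1/i)\mu_0^{\phi_i}$ over $\inte U$, and weak convergence gives the last claim.
\end{proof}

\section{An Estimate Along the Subdifferentials}\label{sec:gauge}

With $\gamma$ as in Proposition \ref{prop:algebra}, fix $\theta\in(\gamma,1/\sqrt2)$, and define $\kappa>0$ and $N>1$ by
\begin{equation}\label{eq:constants}
\frac\gamma\theta=1-6\kappa,\qquad 2\theta^2=1-\frac1N.
\end{equation}
Let $0<\delta<1$, and $f_0\geq0$ be a smooth function supported in $(-\delta,0)$ with integral one. Define $f_j$ as in Proposition \ref{prop:thom}, and abbreviate $f_j(\sigma)$ by $f_j$. These functions vanish for $|v|\geq2$. Writing $\sigma_+:=\max\{\sigma,0\}$, we have
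\begin{equation}\label{eq:f}
f_0\sigma_+=0,\qquad f_1=1\ \text{ for }\ \sigma\geq0,\qquad f_2\leq\sigma_++\delta,\qquad f_3\leq\sigma_+^2+\delta.
\end{equation}
For a convex Lipschitz function $u$ on a closed ball $\Omega$, and a bounded Borel function $\tau\geq0$ on the part of $\Sigma_u$ over $\inte\Omega$, set
$$
\E(u,\tau):=\int\Big(\theta^2\tau^2f_0+\sigma_+-\min\{\tau,N\sigma_+\}\Big)d\mu_2+\kappa\int\big(\tau f_0-4f_1\big)\,d\mu_1.
$$
Here and throughout this section the measures are restricted to $TM|_{\inte\Omega}$. Note that $\E$ is convex in $\tau$. It will be the error term in our main estimate.

\begin{proposition}\label{prop:gauge}
For every such $u$ there exists a gauge $\tau$ with $\E(u,\tau)<\delta$, such that $\tau<1$ on $\Sigma_u$, and $\tau(v)\geq1/16$ whenever $|v|\leq1/2$.
\end{proposition}

Let $v_0(p)$ be the element of least norm in $\partial u(p)$. First we show that $\mu_1$ and $\mu_2$ cannot be too concentrated away from $v_0$ (Section \ref{subsec:contraction}). This reduces the problem to a computation on rays, which produces a discontinuous solution (Section \ref{subsec:rays}). Then we approximate that solution by gauges.

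\subsection{Contraction}\label{subsec:contraction}
For $\eta>0$ consider the Moreau envelope
$$
u_\eta(p):=\min_{q\in\Omega}\Big(u(q)+\frac{\dist(p,q)^2}{2\eta}\Big).
$$
It is convex, because $\dist^2$ is convex on $M\times M$, and $u_\eta\to u$ uniformly on $\Omega$ as $\eta\to0$. The minimum is attained at $p_\eta:=\rho_{\eta u}(p)$, and $u_\eta$ is $\C^1$ with gradient $v_\eta(p):=-\eta^{-1}\log_pp_\eta$. The parallel translate of $v_\eta(p)$ to $p_\eta$ lies in $\partial u(p_\eta)$. Adding the subgradient inequalities at $p$ and $p_\eta$ gives
\begin{equation}\label{eq:moreau}
\langle v_\eta(p),v\rangle\geq|v_\eta(p)|^2\qquad\text{for all }v\in\partial u(p).
\end{equation}
Thus $|v_\eta|\leq|v_0|$. Since $\Sigma_u$ is closed, every limit point of $v_\eta(p)$ as $\eta\to0$ lies in $\partial u(p)$. Hence $v_\eta(p)\to v_0(p)$ at every point $p\in\inte\Omega$.

\begin{lemma}\label{lem:contraction}
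For $0<\lambda<1$ let $\Phi_\lambda(p,v):=\big(p,\lambda v+(1-\lambda)v_0(p)\big)$. Then
$$
\mu_j\geq\lambda^{6-2j}\,(\Phi_\lambda)_*\mu_j,\qquad j=1,2.
$$
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a continuous function with compact support in $TM|_{\inte\Omega}$. If $\phi$, $\psi$ are smooth with positive definite Hessians, then Lemma \ref{lem:monotone} yields
$$
P_j\big(\lambda\nabla^2\phi+(1-\lambda)\nabla^2\psi\big)\geq\lambda^{n-2j}P_j(\nabla^2\phi).
$$
Since $n\leq6$, it follows that
$$
\int\chi\,d\mu_j^{\lambda\phi+(1-\lambda)\psi}\geq\lambda^{6-2j}\int\chi\big(p,\lambda v+(1-\lambda)\nabla\psi(p)\big)\,d\mu_j^\phi.
$$
By Lemma \ref{lem:smooth} and weak continuity, the same holds for $\phi=u$ and $\psi=u_\eta$. Now let $\eta\to0$. The left side tends to $\int\chi\,d\mu_j^u$ by weak continuity, and the integral on the right tends to $\int\chi\circ\Phi_\lambda\,d\mu^u_j$ by dominated convergence.
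\end{proof}

Where $v\neq v_0(p)$, write $v=v_0(p)+te$ with $|e|=1$ and $t>0$, and disintegrate $\mu_j$ with respect to $(p,e)$. The map $\Phi_\lambda$ fixes $(p,e)$ and multiplies $t$ by $\lambda$. So almost every conditional measure $\nu$ on $(0,\infty)$ satisfies the inequality of the lemma, first for rational $\lambda$ and then for all $\lambda$. This means that $t^{2j-6}\nu$, as a distribution in the variable $\log t$, has nonpositive derivative. Therefore
\begin{equation}\label{eq:ray}
\nu=g(t)\,t^{5-2j}\,dt,\qquad\text{where $g\geq0$ is nonincreasing.}
\end{equation}

\subsection{Integration on rays}\label{subsec:rays}
Define $\tau_0$ on $\Sigma_u$ by
$$
\tau_0(p,v):=\frac{\big(1-\langle v_0(p),v\rangle\big)_+^2}{2\big(1-|v_0(p)|^2\big)}\quad\text{if }|v_0(p)|<1,\qquad\tau_0(p,v):=0\quad\text{otherwise}.
$$
In the first case, $\sqrt{\tau_0}$ is the positive part of the affine function tangent to $\sqrt\sigma$ at $v_0(p)$.

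\begin{lemma}\label{lem:rays}
$\E(u,\tau_0)\leq0$.
\end{lemma}

\begin{proof}
We show that both integrals in $\E$ are nonpositive. Where $v=v_0$ or $|v_0|\geq1$, we have $\tau_0=\sigma_+$, and both integrands are nonpositive by \eqref{eq:f}. So it suffices to integrate over a ray $v_0+te$, with $s:=1-|v_0|^2>0$, against a measure of the form \eqref{eq:ray}. Since $v_0$ has least norm in the convex set $\partial u(p)$, only rays with $\beta:=\langle v_0,e\rangle\geq0$ occur. On such a ray
$$
\sigma=\frac{s-2\beta t-t^2}{2},\qquad\sigma'=-(\beta+t),\qquad\tau_0=\frac{(s-\beta t)_+^2}{2s}.
$$
Let $T>0$ be the zero of $\sigma$, so that $s=T(2\beta+T)$. Note that $f_0=0$ for $t\leq T$.

First consider $\mu_1$. Let $G(t):=\int_0^tg(r)r^3dr$. Then $g(t)t^4\leq4G(t)$. For $t\geq T$ we have $\tau_0\leq s/2\leq-t\sigma'$. Thus
$$
\int_0^\infty\tau_0f_0\,gt^3\,dt\leq-4\int_0^\infty G\,(f_1\circ\sigma)'\,dt=4\int_0^\infty f_1\,gt^3\,dt,
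$$
as required.

Next consider $\mu_2$, and set
$$
k:=1+\frac{\beta^2}{s}=\frac{(\beta+T)^2}{T(2\beta+T)}\leq\frac{\beta+T}{T}.
$$
On $[0,T]$ we have $\tau_0-\sigma=kt^2/2$. As $\tau_0$ is nonincreasing and $\tau_0(T)=kT^2/2$, this also gives $\sigma\geq k(T^2-t^2)/2$ there. Hence, substituting $z=t^2/T^2$ and using \eqref{eq:constants},
\begin{align*}
\int_0^T\big(\min\{\tau_0,N\sigma\}-\sigma\big)\,gt\,dt
&\geq g(T)\frac{kT^4}{4}\int_0^1\min\{z,(N-1)(1-z)\}\,dz\\
&=\theta^2g(T)\frac{kT^4}{4}.
\end{align*}
For $t\geq T$ we have $s-\beta t\leq t(\beta+t)$. So, as long as $\tau_0>0$,
$$
\frac{d}{dt}\log\frac{\tau_0^2\,t}{\beta+t}=\frac{\beta}{t(\beta+t)}-\frac{4\beta}{s-\beta t}\leq0.
$$
Therefore, for all $t\geq T$,
$$
\frac{\tau_0^2\,t}{\beta+t}\leq\frac{k^2T^4}{4}\cdot\frac{T}{\beta+T}\leq\frac{kT^4}{4}.
$$
Since $\int_T^\infty(\beta+t)f_0\,dt=1$, we conclude that
$$
\theta^2\int_0^\infty\tau_0^2f_0\,gt\,dt\leq\theta^2g(T)\frac{kT^4}{4}.
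$$
Comparing this with the estimate on $[0,T]$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauge}]
For $0<\eta<1/2$ let $w_\eta:=v_\eta/\max\{1,|v_\eta|\}$, and set
$$
\tau_\eta(p,v):=\frac{\big(1-\langle w_\eta(p),v\rangle\big)_+^2}{2\big(1-|w_\eta(p)|^2+\eta\big)}+\eta.
$$
This is a gauge, and $\tau_\eta\geq1/16$ for $|v|\leq1/2$. On $\Sigma_u$ we have $\langle w_\eta,v\rangle\geq|w_\eta|^2$ by \eqref{eq:moreau}, and so
$$
\tau_\eta\leq\tfrac12\big(1-|w_\eta|^2\big)+\eta<1.
$$
This bound, together with $v_\eta\to v_0$, shows that $\tau_\eta\to\tau_0$ at all points of $\Sigma_u$ over $\inte\Omega$. By dominated convergence and Lemma \ref{lem:rays}, $\E(u,\tau_\eta)<\delta$ for small $\eta$.
\end{proof}

\section{The Obstacle Problem}\label{sec:obstacle}

Here we construct a convex function whose convexity is prescribed by a gauge that is suited to it in the sense of the last section. Fix $\Lambda>0$ so large that
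\begin{equation}\label{eq:Lambda}
N/\Lambda\leq1-6\kappa,\qquad c_0/\Lambda^2\leq\kappa.
\end{equation}
For a number $\tau\geq0$, a vector $v\in T_pM$, and an operator $B\geq0$ on $T_pM$, set
$$
F(\tau,v,B):=\max\big\{\kappa\tau S_1(B),\ \theta^2\tau^2S_2(B),\ \Lambda\sigma_+(v)S_1(B)\big\}.
$$
This function is continuous, and is nondecreasing in $\tau$ and $B$ by Lemma \ref{lem:monotone}.

Let $X\subset M$ be a nonempty compact set. Choose a ball of radius $r_0$ and center $o$ which contains $X$, and let $\Omega$ be the concentric closed ball of radius $r_0+1$. Set $\underline u:=a(\dist(o,\cdot)^2-r_0^2)$. Since $\nabla^2\underline u\geq2aI$, we may fix $a>1$ so large that
\begin{equation}\label{eq:barrier}
F\big(2,\nabla\underline u,(\nabla^2\underline u)^{-1}\big)\leq1\ \text{ on }\Omega,\qquad\underline u>2\diam\Omega\ \text{ on }\partial\Omega.
\end{equation}
Let $L:=2a(r_0+1)>2$, and $\U$ be the set of convex $L$-Lipschitz functions $u$ on $\Omega$ with $u\geq\underline u$ on $\Omega$ and $u\leq0$ on $X$. Then $\U$ contains $\underline u$, is compact in the uniform topology, and does not depend on $\delta$. By \eqref{eq:barrier} and the subgradient inequality, if $u\in\U$ then all points of $\Sigma_u$ with $|v|\leq2$ lie over $\inte\Omega$. In particular $\E(\cdot,\tau)$ is continuous on $\U$ for each gauge $\tau$. The \emph{contact set} of $u\in\U$ is
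$$
Z:=\{(p,v)\in\Sigma_u\mid p\in X,\ u(p)=0\}.
$$

\begin{proposition}\label{prop:obstacle}
For each $\delta$ there exist $u\in\U$ and a gauge $\tau$ such that:
\begin{enumerate}
\item[(i)] $\E(u,\tau)<2\delta$, $\tau\leq2$ on $\Sigma_u\cap\{|v|\leq L\}$, and $\tau(v)\geq1/32$ whenever $|v|\leq1/2$.
\item[(ii)] At each point of $\inte\Omega$ where $u$ is twice differentiable,
$$
F\big(\tau(\nabla u),\nabla u,H^{-1}\big)\leq1\qquad\text{for all}\quad H>\nabla^2u.
$$
\item[(iii)] At each regular point of $\Sigma_u\setminus Z$ with $|v|\leq2$ and $m_0>0$, we have $F(\tau(v),v,B)\geq1$, where $B$ is as in Lemma \ref{lem:tangent}.
\end{enumerate}
\end{proposition}

We begin by solving the problem with given coefficients, using Perron's method \cite{CIL}. Let $\epsilon>0$ be so small that $1/2\leq e^{\epsilon u}\leq2$ for all $u\in\U$, and let $\zeta\colon TM|_\Omega\to(0,1]$ be continuous. We call a continuous function $u$ on $\Omega$ \emph{admissible} for $\zeta$ if
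\begin{equation}\label{eq:admissible}
F\big(e^{\epsilon u(p)}\zeta(\nabla\phi(p)),\nabla\phi(p),(\nabla^2\phi(p))^{-1}\big)\leq1
\end{equation}
whenever $\phi$ is smooth, $u-\phi$ has a local maximum at $p\in\inte\Omega$, and $\nabla^2\phi(p)>0$. The factor $e^{\epsilon u}$ serves only to make the solution depend continuously on $\zeta$.

\begin{lemma}\label{lem:perron}
There is a largest admissible function $u=u[\zeta]$ in $\U$. It satisfies \textup{(ii)} and \textup{(iii)} with $e^{\epsilon u}\zeta$ in place of $\tau$. Furthermore,
\begin{equation}\label{eq:continuity}
\sup_\Omega\big|u[\zeta]-u[\zeta']\big|\leq\frac1\epsilon\sup_{|v|\leq L}|\log\zeta-\log\zeta'|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:barrier}, $\underline u$ is admissible. The maximum of two admissible functions is clearly admissible. So is a uniform limit $u$ of admissible functions $u_i$. Indeed, adding $\dist(p,\cdot)^4$ to $\phi$ makes the maximum of $u-\phi$ at $p$ strict, so $u_i-\phi$ has local maxima at points converging to $p$, and \eqref{eq:admissible} passes to the limit. Since $\U$ is compact and closed under maxima, the supremum $u$ of its admissible elements therefore lies in $\U$ and is admissible. Property (ii) follows at once.

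Suppose that (iii) fails at $(p,v)$. Then there exists $H>0$ with $H^{-1}>B$ and $F(e^{\epsilon u(p)}\zeta(v),v,H^{-1})<1$. Define
$$
\psi(\exp_px):=u(p)+\langle v,x\rangle+\tfrac12\langle Hx,x\rangle.
$$
Choose a closed ball $U\subset\inte\Omega$ about $p$ so small that $\psi<u$ on $U\setminus\{p\}$, by Lemma \ref{lem:tangent}, and such that on $U$
$$
\nabla^2\psi>0,\qquad|\nabla\psi|<L,\qquad F\big(e^{\epsilon\psi}\zeta(\nabla\psi),\nabla\psi,(\nabla^2\psi)^{-1}\big)<1.
$$
Since $(p,v)\notin Z$, we may also assume that $\psi<0$ on $U\cap X$. For small $c>0$, replacing $u$ on $U$ by $\max\{u,\psi+c\}$ does not alter $u$ near $\partial U$, and produces an element of $\U$. This element is admissible, by monotonicity of $F$ in $B$, and exceeds $u$ at $p$, which is a contradiction.

Finally, let $c$ denote the right side of \eqref{eq:continuity}. Only gradients of norm at most $L$ occur in \eqref{eq:admissible} for $L$-Lipschitz functions. So $u[\zeta]-c$ is admissible for $\zeta'$, and hence so is $\max\{u[\zeta]-c,\underline u\}\in\U$. Thus $u[\zeta']\geq u[\zeta]-c$, and \eqref{eq:continuity} follows by symmetry.
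\end{proof}

It remains to match the gauge with the solution. For this we combine a partition of unity with Brouwer's theorem, in the manner of Browder \cite{Br}.

\begin{proof}[Proof of Proposition \ref{prop:obstacle}]
For a gauge $\tau$, let $\U_\tau$ be the set of all $u\in\U$ such that
\begin{equation}\label{eq:open}
\E(u,\tau)<\delta,\qquad\tau<1\ \text{ on }\ \Sigma_u\cap\{|v|\leq L\}.
\end{equation}
This set is open, since $\E(\cdot,\tau)$ is continuous and limits of subgradients are subgradients of the limit. By Proposition \ref{prop:gauge} and compactness, $\U$ is covered by finitely many sets $\U_{\tau_1},\dots,\U_{\tau_l}$, where $\tau_i\geq1/16$ for $|v|\leq1/2$. Let $\chi_1,\dots,\chi_l$ be a continuous partition of unity on $\U$ subordinate to this cover.

The measures $\mu^u_j$ are uniformly bounded on $\{|v|\leq2\}$. So, after decreasing $\epsilon$, we may assume that \eqref{eq:open} implies $\E(u,e^{\epsilon u}\tau)<2\delta$ for all $u\in\U$ and all gauges $\tau$. For each point $t=(t_1,\dots,t_l)$ of the standard simplex set
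$$
\tau^t:=\sum t_i\tau_i,\qquad u^t:=u\big[\min\{\tau^t,1\}\big].
$$
By \eqref{eq:continuity}, $t\mapsto(\chi_1(u^t),\dots,\chi_l(u^t))$ is a continuous map of the simplex to itself. Let $t$ be a fixed point, and $u:=u^t$. Then $u\in\U_{\tau_i}$ whenever $t_i>0$. Since $\E$ is convex in $\tau$, it follows that $u$ and $\tau^t$ satisfy \eqref{eq:open}. In particular $\min\{\tau^t,1\}=\tau^t$ on $\Sigma_u\cap\{|v|\leq L\}$. Thus, by Lemma \ref{lem:perron}, $u$ and the gauge $\tau:=e^{\epsilon u}\tau^t$ have the desired properties.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:convex}}

Both theorems follow from a statement about arbitrary nonempty compact sets $X\subset M$. Let $C:=\conv(X)$ be the smallest closed convex set containing $X$. Write $\Sigma_C$ and $\mu_0^C$ for the subgradient graph and the measure $\mu_0$ of the zero function on $C$. So $\Sigma_C$ consists of the outward normal vectors of $C$. Set
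$$
\G_0(X):=n\,\mu_0^C\big(\{(p,v)\mid p\in X,\ |v|\leq1\}\big).
$$
The dilation $v\mapsto rv$ preserves $\Sigma_C$ and multiplies $W_0$ by $r^n$. Hence, for continuous functions $\chi$ with compact support,
\begin{equation}\label{eq:cone}
\int_{p\in X}\chi(|v|)\,d\mu_0^C=\G_0(X)\int_0^\infty\chi(r)\,r^{n-1}dr.
\end{equation}

\begin{theorem}\label{thm:sets}
If $n\leq6$, then $\G_0(X)\geq|\S^{n-1}|$, with equality only if $\conv(X)$ is flat.
\end{theorem}

\subsection{The inequality}
Let $u$ and $\tau$ be given by Proposition \ref{prop:obstacle}. We work on the part of $\Sigma_u$ where $|v|\leq2$. By (iii), and since $m_j=S_j(B)m_0$ where $m_0>0$,
\begin{equation}\label{eq:super}
\mu_0\leq(\kappa\tau+\Lambda\sigma_+)\,\mu_1+\theta^2\tau^2\mu_2\qquad\text{off }Z.
\end{equation}
Next we claim that
\begin{equation}\label{eq:sub}
\min\{\tau,N\sigma_+\}\,\mu_2+\sigma_+^2|\mu_3|\leq(1-5\kappa)f_1\mu_1.
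\end{equation}
The left side vanishes for $\sigma\leq0$, and $f_1=1$ elsewhere. We compare the densities \eqref{eq:density} in two cases.

Suppose first that all $b_i>0$. Then $u$ is twice differentiable by Lemma \ref{lem:tangent}, and (ii) gives $\Lambda\sigma_+S_1(H^{-1})\leq1$ for $H=\nabla^2u+\eta I$, $\eta>0$. So, by Proposition \ref{prop:algebra},
$$
\Lambda\sigma_+P_2(H)\leq P_1(H),\qquad\Lambda^2\sigma_+^2|P_3(H)|\leq c_0P_1(H).
$$
As $\eta\to0$, $P_j(H)\prod b_i\to m_j$. Thus \eqref{eq:sub} follows from \eqref{eq:Lambda}.

Suppose now that some $b_i=0$. Since $n\leq6$, we have $m_3=0$. Furthermore $m_0m_2\leq\gamma^2m_1^2$. This is trivial if $m_0=0$, and otherwise follows from Proposition \ref{prop:algebra}, because $B$ has rank at most five. On the other hand, (ii) and Lemma \ref{lem:smooth}, applied to the gauge $\theta\tau$, show that $\theta^2\tau^2m_2\leq m_0$ almost everywhere. Hence $\theta^2\tau^2m_2^2\leq\gamma^2m_1^2$. By \eqref{eq:constants} this means $\tau m_2\leq(1-6\kappa)m_1$, which establishes \eqref{eq:sub}.

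Since $u\leq0$ on $X$, we have $u\leq0$ on $C$, and therefore $Z\subset\Sigma_C$. The tangent spaces of two Lipschitz $n$-submanifolds agree almost everywhere on their intersection. So the nonnegative measures $\mu_0$ and $\mu_0^C$ coincide on $Z$, and \eqref{eq:cone} yields
$$
\int_Zf_0\,d\mu_0\leq\alpha\,\G_0(X),\qquad\text{where}\quad\alpha:=\int_0^\infty f_0\Big(\frac{1-r^2}{2}\Big)r^{n-1}dr\geq1.
$$
Let $c$ stand for constants independent of $\delta$, and recall that the total variations of $\mu_j$ on $\{|v|\leq2\}$ are bounded by such a constant. Using Proposition \ref{prop:thom}, then \eqref{eq:f} and \eqref{eq:super}, and then the definition of $\E$, we obtain
\begin{align*}
\alpha\big(|\S^{n-1}|-\G_0(X)\big)
&\leq\int_{\Sigma_u\setminus Z}f_0\,d\mu_0-\int f_1\,d\mu_1+\int f_2\,d\mu_2-\int f_3\,d\mu_3\\
&\leq\int(\kappa\tau f_0-f_1)\,d\mu_1+\int(\theta^2\tau^2f_0+\sigma_+)\,d\mu_2\\
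&\qquad+\int\sigma_+^2\,d|\mu_3|+c\delta\\
&=\E(u,\tau)-(1-4\kappa)\int f_1\,d\mu_1\\
&\qquad+\int\min\{\tau,N\sigma_+\}\,d\mu_2+\int\sigma_+^2\,d|\mu_3|+c\delta.
\end{align*}
Now (i) and \eqref{eq:sub} give our main estimate:
\begin{equation}\label{eq:remainder}
\kappa\int f_1\,d\mu_1\leq\alpha\big(\G_0(X)-|\S^{n-1}|\big)+c\delta.
\end{equation}
The left side is nonnegative and $\alpha\geq1$. So letting $\delta\to0$ shows that $\G_0(X)\geq|\S^{n-1}|$.

\subsection{The case of equality}
Suppose that $\G_0(X)=|\S^{n-1}|$. Let $u_i\in\U$ be the functions obtained above for a sequence $\delta_i\to0$. We may assume that they converge uniformly to $u\in\U$. By \eqref{eq:remainder}, $\mu_1^{u_i}(\{|v|\leq1\})\to0$. On $\Sigma_{u_i}\cap\{|v|\leq1/2\}$ the corresponding gauges lie between $1/32$ and $2$, and $\sigma\geq3/8$. So, by \eqref{eq:sub}, the masses of $\mu_2^{u_i}$ and $|\mu_3^{u_i}|$ on this set tend to zero. By \eqref{eq:super}, so does the mass of $\mu_0^{u_i}$ on the part of this set outside the contact set.

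We claim that $u\geq0$. If not, there is $b>0$ such that $\min u_i\leq-b$ for large $i$. Then $|v|\geq b/\diam\Omega$ on the contact set of $u_i$, by the subgradient inequality. So the total variations of all four measures $\mu_j^{u_i}$ tend to zero on $\{|v|<r\}$, for some fixed $r>0$. This contradicts Proposition \ref{prop:thom}, applied with a fixed function in place of $f_0$ whose composition with $\sigma$ is supported in $\{|v|<r\}$ and has positive integral. Hence $u\geq0$, and therefore $u=0$ on $C$.

Let $p$ be a relative interior point of $C$, and $\Pi$ be a plane tangent to $C$ at $p$. We have to show that $K(\Pi)=0$. Apply Lemma \ref{lem:smooth} to each $u_i$, with $j=1$ and the gauge $\kappa\tau$, as permitted by (ii). This yields smooth uniformly Lipschitz functions $\phi_i$, converging uniformly to $u$ near $p$, such that $\nabla^2\phi_i>0$ and
\begin{equation}\label{eq:bound}
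S_1\big((\nabla^2\phi_i)^{-1}\big)\leq64/\kappa\qquad\text{wherever}\quad|\nabla\phi_i|\leq1/2.
\end{equation}
Take normal coordinates $(x,z)\in\Pi\times\Pi^\perp$ at $p$, on a small product of closed balls. There $u(x,0)=0$. Since the Christoffel symbols vanish at $p$, we may assume that the coordinate Hessians satisfy $D^2\phi_i\geq-I$. Then $\phi_i(x,z)+|z|^2$ has a unique minimum point $z_i(x)$ in $z$, with minimum value $\psi_i(x)$. Since $u\geq0$ and $u(x,0)=0$, both $z_i$ and $\psi_i$ tend uniformly to zero. In particular, for large $i$ the minimum is interior, and $z_i$, $\psi_i$ are smooth.

If $\eta_i\to0^+$ slowly enough, then $\psi_i-\eta_i|x|^2$ attains its maximum at points $x_i\to0$. At $p_i:=(x_i,z_i(x_i))$ we have $d\phi_i\to0$, and so $\nabla^2\phi_i-D^2\phi_i\to0$. For $e\in\Pi$ set $\hat e:=(e,Dz_i(x_i)e)$. Then
$$
D^2\phi_i(\hat e,\hat e)+2|Dz_i(x_i)e|^2=D^2\psi_i(e,e)\leq2\eta_i|e|^2.
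$$
Because $\nabla^2\phi_i>0$, it follows that $Dz_i(x_i)\to0$. So the planes $\Pi_i:=\{\hat e\mid e\in\Pi\}$ at $p_i$ converge to $\Pi$, and $\nabla^2\phi_i\leq\epsilon_iI$ on $\Pi_i$ for some positive numbers $\epsilon_i\to0$. The last inequality implies that $(\nabla^2\phi_i)^{-1}\geq Q_i/\epsilon_i$, where $Q_i$ is the orthogonal projection onto $\Pi_i$. Thus, by \eqref{eq:bound} and Lemma \ref{lem:monotone},
$$
|K(\Pi_i)|/\epsilon_i^2=S_1(Q_i/\epsilon_i)\leq64/\kappa.
$$
Hence $K(\Pi)=0$, and Theorem \ref{thm:sets} is proved.

\subsection{Submanifolds and convex hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the image of $\Gamma$. If $(p,v)\in\Sigma_C$ and $p\in X$, then $\langle v,\log_p(\cdot)\rangle$ attains its maximum on $\Gamma$ at $p$. So $v$ is normal to $\Gamma$, and $\langle\II,v\rangle\leq0$. The pullback of $W_0$ to the normal bundle of $\Gamma$ has absolute value $|\det\langle\II,v\rangle|$ times the volume element. Hence the area formula and polar coordinates give
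\begin{equation}\label{eq:compare}
\G_0(X)\leq\int_{\langle\II,\nu\rangle<0}\big|\det\langle\II,\nu\rangle\big|\leq\tilde\G(\Gamma).
\end{equation}
The second inequality holds because $\langle\II,\nu\rangle$ and $\langle\II,-\nu\rangle$ cannot both be negative definite. So \eqref{eq:main} follows from Theorem \ref{thm:sets}, and equality forces $C$ to be flat.

Suppose then that $C$ is flat. Let $V$ be its tangent space at a relative interior point $p$. Then $\log_p$ maps $C$ isometrically onto a convex body $C'$ of $V$. By continuity from the relative interior, the second fundamental form of the submanifold $\exp_p(V)$ vanishes on all of $C$, and the pullback of its metric agrees to first order with the Euclidean metric on all of $C'$. Hence $\Gamma':=\log_p(\Gamma)\subset T_pM\simeq\R^n$ satisfies $\tilde\G(\Gamma')=\tilde\G(\Gamma)$, and its convex hull is $C'$. By the Chern-Lashof theorem, $\tilde\G(\Gamma')=|\S^{n-1}|$ exactly when $\Gamma'$ is embedded as the relative boundary of $C'$. This proves both directions of the equality statement.
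\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $C$ and $C^t$ be the convex bodies bounded by $\Gamma$ and $\Gamma^t$. The nonzero vectors in $\Sigma_{C^t}$ are the positive multiples of the outward unit normal of $\Gamma^t$, which is Lipschitz. So $\G_0(C^t)=\int_{\Gamma^t}GK$. As $t\to0$, the nearest point projections onto $C^t$ converge to that onto $C$. Thus $\G_0(C^t)\to\G_0(C)$, by weak continuity of $\mu_0$ and \eqref{eq:cone}; cf.\ \cite[Prop.~3.5]{GS}. Hence $\G(\Gamma)=\G_0(C)$, and Theorem \ref{thm:sets} applies.
\end{proof}

\begin{note}
By \eqref{eq:compare}, for a hypersurface $\Gamma$ the integral of $|GK|$ over the points where $\II$ is definite is already at least $|\S^{n-1}|$, with equality only if $\conv(\Gamma)$ is flat. For $n=3$ this is the result on total positive curvature and tight surfaces in \cite{GHRS}, obtained here with no information on the regularity of the convex hull.
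\end{note}

\begin{note}\label{note:limit}
The assumption $n\leq6$ was used in two essential ways. First, $\mu_2$ has degree $n-4\leq2$ in the Hessian. This gave the weight $t$ in \eqref{eq:ray}, which allowed any $\theta^2<1/2$ in Lemma \ref{lem:rays}. Second, at singular points of $u$ at most five of the $b_i$ are nonzero. This gave $\gamma^2<1/2$, and eliminated $S_3$, whose sign is not determined by that of $K$ \cite{Ge}. Both facts fail for $n=7$. Indeed \eqref{eq:S2} is an equality, with constant $5/9$, for the curvature tensor on $\R^6$ whose sectional curvature is the square of the standard symplectic form.
\end{note}

\begin{thebibliography}{99}

\bibitem{BGS} W.~Ballmann, M.~Gromov, and V.~Schroeder, \emph{Manifolds of nonpositive curvature}, Progr. Math. 61, Birkh\"auser, 1985.

\bibitem{Ba} V.~Bangert, \emph{Analytische Eigenschaften konvexer Funktionen auf Riemannschen Mannigfaltigkeiten}, J. Reine Angew. Math. 307/308 (1979), 309--324.

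\bibitem{Br} F.~E.~Browder, \emph{The fixed point theory of multi-valued mappings in topological vector spaces}, Math. Ann. 177 (1968), 283--301.

\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{CGW} S.~Chen, M.~Ghomi, and P.~Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2609.20517.

\bibitem{Ch1} S.-S.~Chern, \emph{A simple intrinsic proof of the Gauss-Bonnet formula for closed Riemannian manifolds}, Ann. of Math. 45 (1944), 747--752.

\bibitem{Ch2} S.-S.~Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955), 117--126.

\bibitem{CL} S.-S.~Chern and R.~K.~Lashof, \emph{On the total curvature of immersed manifolds}, Amer. J. Math. 79 (1957), 306--318.

\bibitem{CIL} M.~G.~Crandall, H.~Ishii, and P.-L.~Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

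\bibitem{EG} L.~C.~Evans and R.~F.~Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{Fu} J.~H.~G.~Fu, \emph{Monge-Amp\`ere functions, I}, Indiana Univ. Math. J. 38 (1989), 745--771.

\bibitem{Ge} R.~Geroch, \emph{Positive sectional curvatures does not imply positive Gauss-Bonnet integrand}, Proc. Amer. Math. Soc. 54 (1976), 267--270.

\bibitem{G1} M.~Ghomi, \emph{Isoperimetric and total curvature inequalities in Cartan-Hadamard manifolds with nullity}, arXiv:2605.24638.

\bibitem{G2} M.~Ghomi, \emph{Total curvature and isoperimetric inequalities in pinched Cartan-Hadamard manifolds}, arXiv:2608.12020.

\bibitem{GHRS} M.~Ghomi, J.~A.~Hoisington, M.~Raffaelli, and J.~I.~Stavroulakis, \emph{Total absolute curvature and rigidity of surfaces in Cartan-Hadamard manifolds}, arXiv:2604.25024.

\bibitem{GSp} M.~Ghomi and J.~Spruck, \emph{Total curvature and the isoperimetric inequality in Cartan-Hadamard manifolds}, J. Geom. Anal. 32 (2022), Paper No.~50.

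\bibitem{GS0} M.~Ghomi and J.~I.~Stavroulakis, \emph{Total curvature of convex hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2601.13280.

\bibitem{GS} M.~Ghomi and J.~I.~Stavroulakis, \emph{Total curvature, Thom forms, and the ABP method in Cartan-Hadamard manifolds}, arXiv:2612.42291.

\bibitem{Kl} B.~Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. 108 (1992), 37--47.

\bibitem{MTW} X.-N.~Ma, N.~S.~Trudinger, and X.-J.~Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005), 151--183.

\bibitem{MQ} V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem{Mi} G.~J.~Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.

\bibitem{OAI} OpenAI, \emph{Generalized Cartan-Hadamard isoperimetry and Euclidean equality rigidity}, preprint, 2026, \texttt{github.com/openai/math}.

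\bibitem{SS} V.~Schroeder and M.~Strake, \emph{Local rigidity of symmetric spaces of nonpositive curvature}, Proc. Amer. Math. Soc. 106 (1989), 481--487.

\bibitem{WS} T.~J.~Willmore and B.~A.~Saleemi, \emph{The total absolute curvature of immersed manifolds}, J. London Math. Soc. 41 (1966), 153--160.

\end{thebibliography}

\end{document}
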